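\documentclass[12pt]{amsart}
\usepackage{hyperref,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[The action of $\pi_1$ on $\pi_2$ in positive curvature]{On the action of the fundamental group on the second homotopy group in positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We show that $S^2\times RP^2$ has a metric of positive sectional curvature. We also construct closed positively curved manifolds of dimensions five and seven in which a generator of $\pi_1$ acts by $-1$ on $\pi_2=\mathbb Z$. This disproves both of the restrictions on the action of $\pi_1$ on $\pi_2$ stated by Schoen in 2023, each in the lowest possible dimension. The four dimensional example is a quotient of a positively curved metric on $S^2\times S^3$ with a free isometric action of $S^3$. The main tool is an equivariant second order perturbation of metrics with nonnegative curvature.
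\end{abstract}

\maketitle

\section{Introduction} The classical way to separate positive from nonnegative sectional curvature, for closed manifolds with finite fundamental group, is the theorem of J. L. Synge \cite{S}. It excludes $RP^2\times RP^2$, for instance. In the other direction, S. Brendle and P.-K. Hung \cite{BH} recently found a metric of positive curvature on $S^2\times S^2$. A shorter construction was given by F. Fang and Y. Wu \cite{FW}, and metrics which submerge onto a factor appear in \cite{CGS}. S. Guo, E. X. Fang and J. Lu \cite{GFL} treated $S^2\times S^3$, and S. S. Ottenburger \cite{Ot} treated cyclic quotients of it whose deck transformations are isotopic to the identity.

In this paper we ask whether a deck transformation of a positively curved manifold can reverse a class in $\pi_2$. This happens in dimensions $4k+2$, for the nonorientable quotient of $CP^{2k+1}$. The two main theorems of R. Schoen's preprint \cite{Sc} concern the remaining dimensions. The first asserts that in odd dimensions no element of $\pi_1$ sends a nonzero element of $\pi_2$ to its negative, and that there is no {\it incompressible} $RP^2$, meaning a map from $RP^2$ which is nontrivial on $\pi_1$ and on $\pi_2$. The second asserts that in dimensions $4k$ the action of $\pi_1$ on $\pi_2$ is trivial, so that $S^2\times RP^2$ would be excluded. We show that neither statement holds. A gap in the argument of \cite{Sc} is described in Remark \ref{gap}.

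In dimension three positive curvature forces $\pi_2=0$, by R. Hamilton's classification \cite{H}. For the next two odd dimensions we prove the following.

\begin{theorem}\label{intro_odd} There are closed manifolds of positive curvature in dimensions five and seven for which $\pi_2=\mathbb Z$ and $\pi_1$ is generated by an element acting by $-1$ on $\pi_2$. In dimension five there is such a quotient of $S^2\times S^3$ with $\pi_1=\mathbb Z_4$. In dimension seven there are infinitely many homotopy types with $\pi_1=\mathbb Z_2$, each containing an incompressible $RP^2$.
\end{theorem}

Our result in dimension four comes from a more symmetric one in dimension five. We regard $S^3$ as the group $SU(2)$.

\begin{theorem}\label{intro_even} The manifold $S^2\times RP^2$ has a metric of positive curvature. More generally, $S^2\times S^3$ has a metric of positive curvature which is invariant under all right translations of $S^3$, and so $S^2\times (S^3/K)$ has positive curvature for every closed subgroup $K$.
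\end{theorem}

By the theorems of Myers and Synge, it follows that the closed four dimensional product manifolds which admit positive curvature are exactly $S^2\times S^2$ and $S^2\times RP^2$. It also follows that, for $2\leq n\leq 7$, the group $\pi_1$ can act nontrivially on $\pi_2$ in positive curvature if and only if $n\neq 3$. We do not decide the dimensions $n\geq 8$ with $n\not\equiv 2\pmod 4$. As far as we know, the examples in dimensions four and five and the invariant metric on $S^2\times S^3$ are new. The seven dimensional examples need only an involution of the classical metrics of J.-H. Eschenburg \cite{E}, whose isometries are studied in \cite{GSZ}, and they may have been noticed by others.

In dimensions four and five we follow \cite{BH} in perturbing a Cheeger deformation \cite{C,M} and minimizing over nearby planes. From \cite{FW} we take the idea of first obtaining a second order term which is only nonnegative, and then using a left invariant metric on the group to make the flat surfaces drift across its zeros. From \cite{GFL} we take the idea of a perturbation which oscillates along short circles. The difficulty is to respect the deck transformation, which the perturbations of \cite{FW} and \cite{GFL} do not. For Theorem \ref{intro_odd} we use an invariant perturbation whose gain vanishes at two phases of the circle, and we couple the circle to the rotation group so that the phase also drifts. For Theorem \ref{intro_even} we find an $S^3$-invariant perturbation which solves the Codazzi equation on every flat surface, so that nothing is lost in the minimization.

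\section{Flat surfaces in manifolds with nonnegative curvature}

This section collects the perturbation formulas. We write $R(X,Y,Z,U)=\langle R(X,Y)U,Z\rangle$, so that $R(X,Y,X,Y)\geq 0$ on a sphere. Let $M$ be a closed manifold with a fixed reference inner product on $T^*M$, and let $\cG$ be the bundle of two-planes in $T^*M$. We use cotangent planes because the set of flat planes will then be independent of our parameters.

Let $g$ be a metric, let $h,k$ be symmetric two-tensors, and put $g_t=g+th+t^2k$. For $\Pi\in\cG$ take a basis which is orthonormal for the reference inner product, and let $X,Y$ be the dual vectors with respect to $g$. The expansion
\begin{equation}\label{expand}
R^{g_t}(X,Y,X,Y)=\Phi+t\,\Lambda h+t^2(Qh+\Lambda k)+O(t^3)
\end{equation}
defines smooth functions on $\cG$, with $\Lambda h$ linear and $Qh$ quadratic in $h$.

\begin{definition} The metric $g$ is {\it nondegenerate along} a compact submanifold $\cZ\subset\cG$ if $\Phi\geq 0$, the zero set of $\Phi$ is $\cZ$, and the Hessian $H$ of $\Phi$ is positive definite on the normal bundle of $\cZ$. In this case $h$ is {\it admissible} if $\Lambda h=0$ on $\cZ$. We then let $\ell$ be the differential of $\Lambda h$ at points of $\cZ$, and define a function on $\cZ$ by
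\[ Bh=Qh-\tfrac12H^{-1}(\ell,\ell). \]
\end{definition}

Versions of the following criterion are used in \cite{BH,FW,GFL}.

\begin{lemma}\label{criterion} Suppose that $g$ is nondegenerate along $\cZ$, that $h$ is admissible, and that $Bh+\Lambda k>0$ on $\cZ$. Then $g_t$ has positive curvature for small $t\neq 0$.
\end{lemma}

\begin{proof} If $y$ is the normal coordinate in a tubular neighborhood of $\cZ$, then (\ref{expand}) equals
\[ \tfrac12H(y,y)+t\,\ell(y)+t^2(Qh+\Lambda k)+O(|y|^3+|t|^3), \]
with coefficients evaluated on $\cZ$. Completing the square shows that the quadratic part is positive definite in $(y,t)$. By compactness the expression is positive for all small $(y,t)\neq 0$, uniformly on $\cZ$. Outside a neighborhood of $\cZ$ the function $\Phi$ has a positive lower bound.
\end{proof}

To compute these quantities, recall that the first variations of the connection and of the curvature are
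\begin{align}
2\Gamma(X,Y,Z)&=(\nabla_Xh)(Y,Z)+(\nabla_Yh)(X,Z)-(\nabla_Zh)(X,Y),\label{gamma}\\
\dot R(X,Y,Z,U)&=(\nabla_X\Gamma)(Y,U,Z)-(\nabla_Y\Gamma)(X,U,Z)\label{rdot}\\
&\qquad+h(R(X,Y)U,Z).\notag
\end{align}
These expressions involve $g$ only through its connection.

Now let $\Sigma$ be a totally geodesic flat surface, with parallel coordinate fields $\partial_1,\partial_2$ which equal $X,Y$ at the given point. Since $R(\partial_1,\partial_2)\partial_j=0$, both $\Phi$ and its derivative along the fiber of $\cG$ vanish at $\Pi$. The second fundamental form of $\Sigma$ in $g_t$ is $tS+O(t^2)$, where $\langle S_{ij},U\rangle=\Gamma(\partial_i,\partial_j,U)$ for normal vectors $U$. If $c$ is a geodesic of $\Sigma$, varied with a compactly supported normal field $U$, then (\ref{gamma}) and an integration by parts give
\begin{equation}\label{firstvar}
\delta\int h(\dot c,\dot c)=-2\int\langle S(\dot c,\dot c),U\rangle.
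\end{equation}

\begin{lemma}\label{gauss} At $\Pi$ we have, for normal vectors $U$,
\begin{align}
\Lambda h&=\partial_1\partial_2h_{12}-\tfrac12\partial_1^2h_{22}-\tfrac12\partial_2^2h_{11},\label{linear}\\
\dot R(\partial_1,\partial_2,U,\partial_j)&=\langle\nabla_1S_{2j}-\nabla_2S_{1j},U\rangle.\label{codazzi}
\end{align}
If $g+th$ induces a flat metric on $\Sigma$ for all small $t$, then $\Lambda h=0$ and
\begin{equation}\label{quadratic} Qh=|S_{12}|^2-\langle S_{11},S_{22}\rangle. \end{equation}
\end{lemma}

\begin{proof} By the Gauss equation, (\ref{expand}) is the intrinsic curvature term of $\Sigma$ plus $t^2(|S_{12}|^2-\langle S_{11},S_{22}\rangle)+O(t^3)$. This proves the last assertion. It also reduces (\ref{linear}) to (\ref{rdot}) on the flat surface itself. Formula (\ref{codazzi}) follows from (\ref{rdot}) because the normal bundle of $\Sigma$ is parallel.
\end{proof}

\section{Deforming circle quotients of $S^3\times S^3$}

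We identify the Lie algebra of $S^3$ with $(\mathbb R^3,\times)$, with standard basis $e_1,e_2,e_3$, and use the bi-invariant metric given by the dot product. Let $C$ be the circle $\{\exp(te_3)\}$, and note that $\exp(2\pi e_3)=-1$. In this section $M$ is either of the quotients
\begin{align*}
P&=(S^3\times S^3)/\{(q_1,q_2)\sim(q_1c,q_2c^{-1}),\ c\in C\},\\
P'&=(S^3\times S^3)/\{(q_1,q_2)\sim(q_1c,q_2),\ c\in C\}.
\end{align*}
Put $x_j=\Ad(q_j)e_3$. The map $(x_1,q_2)$ identifies $P'$ with $S^2\times S^3$. The map $(x_1,q_1\exp(\pi e_1)q_2^{-1})$ does the same for $P$.

Using right translations we write a covector on $S^3\times S^3$ as a pair $(L_1,L_2)\in\mathbb R^3\times\mathbb R^3$, and we set
\[ L=L_1+L_2,\qquad m=L_1\cdot x_1. \]
The covectors of $P$ are those with $m=L_2\cdot x_2$, and the covectors of $P'$ are those with $m=0$. The reference inner product is $|L_1|^2+|L_2|^2$.

We borrow the following data from \cite{FW}:
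\[ A(n_1,n_2,n_3)=(n_3,0,n_1),\quad v=(\sqrt2,1,0),\quad w=(2\sqrt2,-1,0). \]
The vector field $W=An\times n=(-n_1n_2,\,n_1^2-n_3^2,\,n_2n_3)$ on the unit sphere satisfies $W(w\cdot n)=1-(v\cdot n)^2$. Therefore
\begin{equation}\label{top} W^2\big((w\cdot n)^2\big)=2\quad\text{wherever } v\cdot n=0. \end{equation}

For $T\geq 1$ and small $\eps$, let $g_{T,\eps}$ be the metric on $M$ whose dual is
\begin{equation}\label{cometric}
|L_1|^2+|L_2|^2+\big[\,|L|^2+Tm^2+\eps\,(AL\cdot L+2m\,v\cdot L)\,\big].
\end{equation}
On $P'$ it does not depend on $T$. To describe it as a Cheeger deformation, let $G=S^3\times C$ act on $S^3\times S^3$ by $(a,c)\cdot(q_1,q_2)=(aq_1c,aq_2)$. The moment map of this action is $(L,m)$. Give $G$ the left invariant metric dual to the form in square brackets. Then
\begin{equation}\label{submersion}
S^3\times S^3\times G\to (M,g_{T,\eps}),\qquad (q,\gamma)\mapsto[\gamma^{-1}\cdot q]
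\end{equation}
is a Riemannian submersion. Indeed its fibers are the orbits of an isometric action of $G\times C$, and at $\gamma=1$ the covector $(L_1,L_2)$ pulls back to $(L_1,L_2,-(L,m))$.

Let $\cZ\subset\cG$ consist of the planes spanned by covectors $(n,0)$ and $(0,n)$ with $|n|=1$. This requires $n\perp x_1,x_2$ on $P$ and $n\perp x_1$ on $P'$. These conditions are independent, so $\cZ$ is a compact submanifold, parametrized by pairs $(p,\pm n)$. The projection $\cZ\to M$ is a submersion everywhere for $P'$. For $P$ it is a submersion on the dense subset where $x_1\neq\pm x_2$.

\begin{lemma}\label{flats} Every element of $\cZ$ is dual to a tangent plane of a totally geodesic flat surface of $g_{T,\eps}$. This surface has coordinates $s_1,s_2$ whose coordinate fields are parallel and are dual to $(n(s),0)$ and $(0,n(s))$, where
\[ s=s_1+s_2,\qquad n'(s)=\eps W(n(s)). \]
\end{lemma}

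\begin{proof} Let the element be $([q_1,q_2],\pm n)$, and let $\gamma(s)=(a(s),c(s))$ be the geodesic of $G$ starting at the identity with momentum $(-n,0)$. The surface
\begin{equation}\label{surface}
(s_1,s_2)\mapsto\big(\exp(s_1n)q_1,\ \exp(s_2n)q_2,\ \gamma(s_1+s_2)\big)
\end{equation}
is flat and totally geodesic in the product, with parallel coordinate fields. The momentum of $\gamma'$ with respect to left translations is conserved, and the orthogonality conditions on $n$ persist along the surface. Hence both coordinate fields are horizontal for (\ref{submersion}), and the surface projects to a totally geodesic flat surface in $M$.

Translating by $\gamma(s)^{-1}$ shows that the coordinate fields are dual to $(n(s),0)$ and $(0,n(s))$ with $n(s)=\Ad(a(s)^{-1})n$. It also shows that
\begin{equation}\label{euler}
a^{-1}a'=-n(s)-\eps An(s),\qquad c^{-1}c'=-\eps\,(v\cdot n(s))\,e_3.
\end{equation}
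Thus $n'=-(a^{-1}a')\times n=\eps W(n)$.
\end{proof}

We call these surfaces the {\it flats} of $g_{T,\eps}$.

\begin{lemma}\label{nondeg} For each $T\geq1$ and all sufficiently small $\eps$, the metric $g_{T,\eps}$ is nondegenerate along $\cZ$. For $\eps=0$ the Hessian $H$ has a positive lower bound independent of $T$.
\end{lemma}

\begin{proof} Suppose first that $\eps=0$. For a plane with orthonormal basis $(L_1,L_2)$, $(L_1',L_2')$, O'Neill's formula \cite{O} gives
\[ 4\Phi\geq\Psi:=|L_1\times L_1'|^2+|L_2\times L_2'|^2+|L\times L'|^2. \]
If the first two terms vanish, both projections of the plane to $\mathbb R^3$ have rank one, so the plane has a basis $(n,0),(0,\tilde n)$. The third term then vanishes only if $\tilde n$ is parallel to $n$. So $\cZ$ is the zero set of $\Psi$.

A plane near $\cZ$ has a basis $(n,y),(\tilde y,\tilde n)$, where $n,\tilde n$ are nearby unit vectors and $y\perp\tilde n$, $\tilde y\perp n$ are small. In this basis we see that $\Psi$ is at least a fixed positive multiple of $d^2$, where $d=|y|+|\tilde y|+|n-\tilde n|$. The constraints on covectors give $n\cdot x_1=O(d)$, and on $P$ also $n\cdot x_2=O(d)$. After moving the base point by $O(d)$, the vector $n$ therefore defines an element of $\cZ$. Hence $\Psi$ dominates a multiple of the squared distance to $\cZ$. Since $\Phi=0$ on $\cZ$ by Lemma \ref{flats}, the claims for $\eps=0$ follow.

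For general $\eps$, Lemma \ref{flats} shows that $\Phi$ and its derivatives along the fibers of $\cG$ vanish on $\cZ$. Where $\cZ\to M$ is a submersion this gives $d\Phi=0$, and by continuity $d\Phi=0$ on all of $\cZ$. For small $\eps$ the normal Hessian remains positive definite on a fixed tubular neighborhood of $\cZ$, and $\Phi$ remains positive outside it.
\end{proof}

Given a symmetric tensor $h$, we write $h^\eps$ for the tensor obtained by raising both indices with $g_{T,0}$ and lowering them with $g_{T,\eps}$. The components $h^\eps_{ij}$, as functions on $\cZ$, do not depend on $\eps$. We also use $g_{T,\eps}$ to view $L_1,L_2$ as $\mathbb R^3$-valued one-forms, so that $L_j=n\,ds_j$ on the flats.

\section{Positively curved manifolds in which $\pi_1$ reverses a class of $\pi_2$}

We begin by computing $Bh$ for one tensor on $P$ and one on $P'$, in both cases with $\eps=0$. Symmetric tensors are written as quadratic forms. When $\eps=0$ the vector $n$ is constant on each flat, and by (\ref{surface}) the flat is
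\begin{equation}\label{angles}
[\exp(\alpha n)q_1,\exp(\beta n)q_2],\qquad \alpha=2s_1+s_2,\quad\beta=s_1+2s_2.
\end{equation}

On $P$ let $V$ be the Killing field with flow $[q_1\exp(te_3),q_2]$. It has no zeros, and $m$ is evaluation on $V$. The vector $z_j=\Ad(q_j)(e_1-ie_2)\in\mathbb C^3$ is multiplied by $e^{it}$ when $q_j$ is replaced by $q_j\exp(te_3)$. Hence the complex bilinear form
\[ E(a,b)=(z_1\cdot a)(z_2\cdot b) \]
is well defined on $P$, and $VE=iE$. On $\cZ$ we have $|z_j\cdot n|=1$ and $z_j=(z_j\cdot n)(n-i\,x_j\times n)$. We may therefore define a phase $\chi$ on $\cZ$ by
\begin{equation}\label{phase}
E(n,n)=e^{i\chi},\qquad\text{and then}\qquad z_1\cdot z_2=e^{i\chi}(1-x_1\cdot x_2).
\end{equation}
By (\ref{surface}) and (\ref{euler}), on a flat of $g_{T,\eps}$ the phase depends only on $s$, and
\begin{equation}\label{drift} \chi'(s)=\eps\,v\cdot n(s). \end{equation}
Put $u_j=x_j\times dx_j$. The next estimate follows the method of \cite{GFL}; see also \cite{Ot}.

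\begin{lemma}\label{gain_P} The tensor $h=\operatorname{Im}\big(E(u_1,u_1)-E(u_2,u_2)\big)$ is admissible for $(P,g_{T,0})$, and
\[ Bh=\tfrac94\,T\cos^2\chi+O(1) \]
uniformly on $\cZ$ as $T\to\infty$.
\end{lemma}

\begin{proof} On a flat we have $u_1=n\,d\alpha$ and $u_2=n\,d\beta$, so
\begin{equation}\label{h_flat}
h=3\sin\chi\,(ds_1^2-ds_2^2),\qquad \mathcal L_Vh=3\cos\chi\,(ds_1^2-ds_2^2).
\end{equation}
The coefficients are constant. Thus $h$ is admissible and (\ref{quadratic}) applies. The flats and their normal spaces do not depend on $T$, and $V$ is normal to the flats. Since $h(V,\cdot)=0$, formula (\ref{gamma}) gives
\begin{equation}\label{SV} \langle S_{ij},V\rangle=-\tfrac12(\mathcal L_Vh)_{ij}. \end{equation}

All bounds below refer to the metric $g_0$ given by (\ref{cometric}) with $T=\eps=0$. Write $g_0=\check g+f^{-1}\vartheta^2$, where $\check g$ and $f$ come from the orbit space of $V$ and $\vartheta$ is the connection form with $\vartheta(V)=1$. Then $g_{T,0}=\check g+\lambda\vartheta^2$ with $\lambda=(f+T)^{-1}$. For basic horizontal fields $X,Y$ the Koszul formula gives
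\begin{gather*}
\nabla_XY=\check\nabla_XY-\tfrac12d\vartheta(X,Y)V,\qquad
\nabla_VV=\tfrac12\lambda^2(df)^\sharp,\\
\nabla_XV=\nabla_VX=\tfrac12\lambda\big((\iota_Xd\vartheta)^\sharp-df(X)V\big),
\end{gather*}
with $\sharp$ taken in $\check g$. So the connections are bounded with all derivatives as $T\to\infty$, and $\nabla V=O(T^{-1})$. By (\ref{gamma}) and (\ref{rdot}), the tensors $\Gamma$ and $\dot R$ are bounded in $C^1$. In particular the covectors dual to the $S_{ij}$ are bounded. The dual of $g_{T,0}$ is the dual of $g_0$ plus $T\,V\otimes V$, so (\ref{quadratic}), (\ref{h_flat}) and (\ref{SV}) yield
\[ Qh=\tfrac94\,T\cos^2\chi+O(1). \]

By Lemma \ref{nondeg} it remains to show that $\ell$ is bounded. The $g_{T,0}$-dual of a covector $\xi$ is its $g_0$-dual plus $Tm(\xi)V$, and $m$ vanishes on the planes of $\cZ$. Differentiating $\Lambda h=\dot R(X,Y,X,Y)$ at a point of $\cZ$, we therefore obtain bounded terms together with bounded multiples of $T\dot R(\partial_1,\partial_2,V,\partial_j)$. The functions (\ref{SV}) are constant on the flat, so (\ref{codazzi}) gives
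\[ \dot R(\partial_1,\partial_2,V,\partial_j)=\langle S_{1j},\nabla_2V\rangle-\langle S_{2j},\nabla_1V\rangle=O(T^{-1}). \]
Hence $\ell$ is bounded, and Lemma \ref{gain_P} follows.
\end{proof}

On $P'=S^2\times S^3$ we write $(x,q)=(x_1,q_2)$ and $g_\eps=g_{T,\eps}$. We use the $\mathbb R^3$-valued one-forms $u=x\times dx$ and $\theta=dq\,q^{-1}$.

\begin{lemma}\label{gain_P'} The tensor
\[ h=(v\cdot x)\big(8\,u\cdot\theta-25\,|u|^2\big)+2\,(x\cdot\theta)(v\cdot u) \]
is admissible for $(P',g_0)$, and $Bh=\frac{189}{2}(v\cdot n)^2$.
\end{lemma}

\begin{proof} On the flat (\ref{angles}) we have $u=n\,d\alpha$ and $\theta=n\,d\beta$, so
\begin{equation}\label{h'_flat} h=(v\cdot x)\,d\alpha\,(8\,d\beta-25\,d\alpha). \end{equation}
The metric induced by $g_0+th$ has coefficients depending only on $\alpha$, and its $d\beta^2$ coefficient is constant. Completing the square writes it as a sum of squares of two closed one-forms, so it is flat. Thus $h$ is admissible and (\ref{quadratic}) applies.

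Put $\tau=n\times x$ and $\nu=v\cdot n$. Writing tangent vectors as pairs $(dx,\theta)$, the normal bundle of the flat has the frame
\[ U_1=(n,0),\qquad U_2=(0,\tau),\qquad U_3=(0,x). \]
To find $S$, take a geodesic with $\dot\alpha=a$ and $\dot\beta=b$, and vary it by $\sum r_jU_j$. With $\zeta=r_2\tau+r_3x$ we have $\delta x=r_1n$ and $\delta\theta=\dot\zeta+\zeta\times bn$. Both $\delta u$ and $\delta\theta$ are orthogonal to $n$, and
\[ \delta(v\cdot x)=\nu r_1,\qquad \delta(x\cdot\theta)=br_1+(b-a)r_2+\dot r_3. \]
The variation of $h(\dot c,\dot c)$ is therefore
\[ \nu\big[-a^2(25r_1+2r_2)+2ab(5r_1+r_2)+2a\dot r_3\big]. \]
The last term integrates to zero. By (\ref{firstvar}), the inner products of $S$ with $U_1,U_2,U_3$ are the constants
\begin{equation}\label{S}
S_{\alpha\alpha}:\ \tfrac{\nu}{2}(25,2,0),\qquad
S_{\alpha\beta}:\ -\tfrac{\nu}{2}(5,1,0),\qquad
S_{\beta\beta}:\ (0,0,0).
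\end{equation}

We next find the normal connection. Since $C$ acts trivially on $P'$, we may replace (\ref{submersion}) by the submersion from $S^2\times S^3\times S^3$, where $S^2$ is the unit sphere. In right trivializations its differential is
\[ (y,\zeta_2,\zeta_3)\mapsto(y-\zeta_3\times x,\ \zeta_2-\zeta_3), \]
followed by the rotation $\Ad(\gamma^{-1})$. The horizontal lifts of $\partial_\alpha$ and $\partial_\beta$ turn the three factors about $n$ with angular velocities $(\omega_1,\omega_2,\omega_3)$ equal to $\frac13(2,-1,-1)$ and $\frac13(-1,2,-1)$ respectively. On the group factors the covariant derivative is $\dot\zeta_j-\frac12\omega_j\,n\times\zeta_j$. The horizontal lift of $U_3$ is $(0,\frac12x,-\frac12x)$, and its covariant derivative is
\[ \big(0,\ \tfrac12(\omega_1-\tfrac12\omega_2)\tau,\ -\tfrac12(\omega_1-\tfrac12\omega_3)\tau\big). \]
Projecting, and using $\tau\times x=-n$, we obtain
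\begin{equation}\label{normal}
12\,\nabla_\alpha U_3=-5U_1+10U_2,\qquad 12\,\nabla_\beta U_3=U_1-5U_2.
\end{equation}
The horizontal lifts of $U_1,U_2$ are constant combinations of $(n,0,0)$, $(0,\tau,0)$ and $(0,0,\tau)$. Their derivatives are combinations of $(0,x,0)$ and $(0,0,x)$, so the derivatives of $U_1,U_2$ along the flat are multiples of $U_3$.

It now follows from (\ref{S}) that $\nabla_\alpha S_{\beta j}-\nabla_\beta S_{\alpha j}$ is orthogonal to $U_1$ and $U_2$. Its inner product with $U_3$ is $\langle S_{\alpha j},\nabla_\beta U_3\rangle-\langle S_{\beta j},\nabla_\alpha U_3\rangle$. By (\ref{S}) and (\ref{normal}) this equals
\[ \tfrac{\nu}{24}\big[(25-10)+(-25+10)\big]=0\quad\text{and}\quad -\tfrac{\nu}{24}(5-5)=0 \]
for $j=\alpha$ and $j=\beta$ respectively. By (\ref{codazzi}), the derivative of $\Lambda h$ along the fibers of $\cG$ vanishes on $\cZ$. Since $\Lambda h=0$ on $\cZ$ and $\cZ\to P'$ is a submersion, we conclude that $\ell=0$.

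Finally, $\partial_1\wedge\partial_2=3\,\partial_\alpha\wedge\partial_\beta$, so $Bh=Qh=9|S_{\alpha\beta}|^2$. The covector dual to $S_{\alpha\beta}$ is $(L_1,L_2)=\frac{\nu}{2}(5\tau,-\tau)$, and by (\ref{cometric}) its squared length is $\frac{\nu^2}{4}(25+1+16)$. This proves Lemma \ref{gain_P'}.
\end{proof}

We will repeatedly use a simple consequence of compactness. If $F,\tilde F$ are continuous on a compact set, $F\geq0$, and $\tilde F>0$ on the zero set of $F$, then $F+\delta\tilde F>0$ for all small $\delta>0$. We can now prove the odd dimensional result, Theorem \ref{intro_odd}.

\begin{theorem}\label{odd} {\rm (a)} There is a metric of positive curvature on $S^2\times S^3$ with a free isometric action of $\mathbb Z_4$ whose generator acts by $-1$ on $\pi_2$.

{\rm (b)} Infinitely many homotopy types of closed simply connected seven-manifolds with $\pi_2=\mathbb Z$ have a metric of positive curvature and a free isometric involution acting by $-1$ on $\pi_2$. Each quotient contains an incompressible $RP^2$.
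\end{theorem}

\begin{proof} For (a), define a diffeomorphism of $P$ by
\[ \sigma[q_1,q_2]=[q_2\exp(\pi e_3),q_1]. \]
Then $\sigma^2[q_1,q_2]=[-q_1,q_2]$. This is an involution without fixed points, so $\sigma$ generates a free action of $\mathbb Z_4$. On $S^3\times S^3$ the map inverts the circle by which we divide. Since the boundary map $\pi_2(P)\to\pi_1(C)$ is an isomorphism, $\sigma$ acts by $-1$ on $\pi_2(P)$.

The map $\sigma$ exchanges $x_1$ with $x_2$ and $L_1$ with $L_2$. It preserves $m$ and takes $E(a,b)$ to $-E(b,a)$. So it preserves $g_{T,\eps}$, the tensor $h$ of Lemma \ref{gain_P}, and $h^\eps$. It also preserves
\begin{align*}
k_1&=-\big(\operatorname{Re}(z_1\cdot z_2)\big)^2\,|L_1-L_2|^2,\\
k_2&=-(1-x_1\cdot x_2)\,\big(w\cdot(L_1-L_2)\big)^2,\\
k_3&=(x_1\cdot x_2)\,|L_1+L_2|^2.
\end{align*}

On a flat of $g_{T,\eps}$ we have $h^\eps=3\sin\chi\,(ds_1^2-ds_2^2)$, where $\chi$ is a function of $s_1+s_2$. Hence $h^\eps$ is admissible by (\ref{linear}). On the same flat $x_1\cdot x_2=\cos\phi$, where $\phi$ differs from $s_1-s_2$ by a constant. We also have $L_1+L_2=n\,ds$ and $L_1-L_2=n\,d\phi$, and (\ref{linear}) becomes
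\[ \Lambda(a\,ds^2+b\,d\phi^2)=-2(\partial_\phi^2a+\partial_s^2b). \]
By Lemma \ref{flats} and (\ref{drift}), the operator $\partial_s$ acts on functions of $(n,\chi)$ as $\eps D$, where $D=W+(v\cdot n)\partial_\chi$. Using (\ref{phase}) we find that, on $\cZ$ and for $\eps\neq0$,
\begin{align*}
F_1:=\eps^{-2}\Lambda k_1&=2(1-\cos\phi)^2\,D^2(\cos^2\chi),\\
F_2:=\eps^{-2}\Lambda k_2&=2(1-\cos\phi)\,W^2\big((w\cdot n)^2\big),\\
F_3:=\Lambda k_3&=2\cos\phi.
\end{align*}
These three functions are independent of $T$ and $\eps$.

On the set $\cZ_1\subset\cZ$ where $\cos\chi=0$ we have $F_1=4(1-\cos\phi)^2(v\cdot n)^2\geq0$. On the set $\cZ_2\subset\cZ_1$ where $F_1=0$, formula (\ref{top}) gives $F_2=4(1-\cos\phi)\geq0$. Where $F_2$ also vanishes we have $F_3=2$. We apply the compactness observation on $\cZ_2$, then on $\cZ_1$, and then on $\cZ$. This gives positive constants $\delta_j$ such that
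\[ \tfrac94\cos^2\chi+\delta_1F_1+\delta_2F_2+\delta_3F_3>0\quad\text{on }\cZ. \]
By Lemma \ref{gain_P} we can fix $T$ so large that $Bh+T\sum\delta_jF_j>0$ for $g_{T,0}$. The function $Bh^\eps$, computed for $g_{T,\eps}$, depends continuously on $\eps$ on the fixed compact set $\cZ$. We can therefore fix a small $\eps\neq0$ for which $g_{T,\eps}$ is nondegenerate and $Bh^\eps+T\sum\delta_jF_j>0$. By Lemma \ref{criterion}, the $\sigma$-invariant metric
\[ g_{T,\eps}+t\,h^\eps+t^2\,T\big(\delta_1\eps^{-2}k_1+\delta_2\eps^{-2}k_2+\delta_3k_3\big) \]
has positive curvature for small $t\neq0$. This proves (a).

For (b), let $p_1,p_2,p_3$ be pairwise coprime positive odd integers with sum $p$. Let $N$ be the quotient of $SU(3)$ by the circle action
\[ z\cdot U=\Delta(z)\,U\diag(1,1,z^{-p}),\qquad \Delta(z)=\diag(z^{p_1},z^{p_2},z^{p_3}). \]
The matrix $U$ is determined by its first two columns $(a,b)$, on which $z$ acts by $\Delta(z)$. If both are fixed, then two of the numbers $z^{p_j}$ equal $1$, so $z=1$. Thus $N$ is a simply connected manifold with $\pi_2(N)\cong\pi_1(S^1)$. The group $H^4(N;\mathbb Z)$ has order $p_1p_2+p_1p_3+p_2p_3$ (see \cite{BGM,E}), so infinitely many homotopy types occur.

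We recall Eschenburg's argument in order to specify the metric. Let $K=S(U(2)\times U(1))$, and split $\mathfrak{su}(3)=\mathfrak k\oplus\mathfrak p$ orthogonally. Take the left invariant metric with dual $|\xi|^2+|\xi_{\mathfrak k}|^2$. It is a quotient of a bi-invariant metric on $SU(3)\times K$, and it is preserved by right translations from $K$, by the circle, and by complex conjugation. By O'Neill's formula, covectors $\xi,\eta$ spanning a flat plane satisfy $[\xi,\eta]=[\xi_{\mathfrak k},\eta_{\mathfrak k}]=0$. Then $[\xi_{\mathfrak p},\eta_{\mathfrak p}]=0$, and since $CP^2$ has rank one we may assume $\eta\in\mathfrak k$. Either the plane lies in $\mathfrak k$ and contains its center, or $\eta$ commutes with $\xi_{\mathfrak p}\neq0$. In both cases the plane contains $i(I-3yy^*)$ for a unit vector $y\in\mathbb C^3$ with $|y_3|\in\{0,1\}$. The value of this covector on the generator of the circle is a nonzero multiple of
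\[ \sum_j p_j|(Uy)_j|^2-p\,|y_3|^2. \]
This is not zero, because the sum lies strictly between $0$ and $p$. So no flat plane is horizontal, and $N$ has positive curvature.

Now consider the map $(a,b)\mapsto(\bar b,-\bar a)$. It is complex conjugation followed by a right translation from $K$, so it is an isometry. It inverts the circle action, and hence induces an isometry $\gamma$ of $N$ which acts by $-1$ on $\pi_2$. Its square is the action of $z=-1$, because the $p_j$ are odd. Thus $\gamma$ is an involution. A fixed point would give $\bar b=\Delta(z)a$ and $-\bar a=\Delta(z)b$. Conjugating the first equation gives $\Delta(z)b=\bar a$, so $a=0$, which is impossible.

Since $\gamma$ has order two, there is a map $RP^2\to N/\langle\gamma\rangle$ which is an isomorphism on $\pi_1$. If we modify it on the two-cell by a generator $\kappa$ of $\pi_2$, the class of its lift to $S^2$ changes by $\pm(\kappa-\gamma\kappa)=\pm2\kappa$. At least one of the two maps is therefore incompressible. This finishes the proof of Theorem \ref{odd}.
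\end{proof}

\begin{remark} The two forms of the odd dimensional statement in \cite{Sc} are not equivalent. In our five dimensional example the element of order two acts trivially on $\pi_2=\mathbb Z$, so there is no incompressible $RP^2$. The seven dimensional examples contradict both forms. We do not know whether an incompressible $RP^2$ can occur in dimension five.
\end{remark}

We turn to dimension four and prove Theorem \ref{intro_even}.

\begin{theorem}\label{even} There is a metric of positive curvature on $S^2\times S^3$ which is invariant under right translations of $S^3$. For every closed subgroup $K\subset S^3$ it induces a metric of positive curvature on $S^2\times(S^3/K)$, and in particular on $S^2\times RP^2$.
\end{theorem}

\begin{proof} Let $h$ be the tensor of Lemma \ref{gain_P'}. We first extend it to a family of admissible tensors for the metrics $g_\eps$. Consider the one-form
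\[ \psi=(v\times x)\cdot(8\theta-25u). \]
On a flat of $g_0$ it restricts to $-(v\cdot\tau)(8\,d\beta-25\,d\alpha)$, and $d(v\cdot\tau)=-(v\cdot x)\,d\alpha$. The flat is totally geodesic, so (\ref{h'_flat}) shows that $h-\Sym\nabla^{g_0}\psi$ restricts to zero on it. Put
\[ h_\eps=\big(h-\Sym\nabla^{g_0}\psi\big)^\eps+\Sym\nabla^{g_\eps}\psi. \]
This depends smoothly on $\eps$, and $h_0=h$. On a flat of $g_\eps$ the first term restricts to zero. The second restricts to the symmetrized derivative of a one-form, which is annihilated by (\ref{linear}). So $h_\eps$ is admissible for $g_\eps$.

For $\eps\neq0$ let $k=-\eps^{-2}(w\cdot L_2)^2$. On the flats it equals $-\eps^{-2}(w\cdot n)^2ds_2^2$, so (\ref{linear}) and Lemma \ref{flats} give
\[ \Lambda k=\tfrac12W^2\big((w\cdot n)^2\big)\quad\text{on }\cZ. \]
This function is independent of $\eps$, and by (\ref{top}) it equals $1$ where $v\cdot n=0$. Fix $\delta>0$ so that $\frac{189}{2}(v\cdot n)^2+\delta\Lambda k>0$ on $\cZ$. By Lemma \ref{gain_P'} and continuity, we can fix a small $\eps\neq0$ for which $g_\eps$ is nondegenerate and $Bh_\eps+\delta\Lambda k>0$. Lemma \ref{criterion} then shows that
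\[ g_\eps+t\,h_\eps+t^2\delta k \]
has positive curvature for small $t\neq0$.

The objects $x,u,\theta,L_1,L_2$ are invariant under right translations of $S^3$, and hence so is this metric. The action is free, so by O'Neill's formula the quotient by any closed subgroup $K$ has positive curvature. If $K$ is the normalizer of $C$, then $S^3/K=RP^2$. This finishes the proof of Theorem \ref{even}.
\end{proof}

\begin{remark} Taking $K$ finite gives positive curvature on $S^2\times RP^3$ and on the product of $S^2$ with the Poincar\'e homology sphere. The latter is a five-manifold with nontrivial perfect fundamental group. Taking $K=S^3$ gives a Riemannian submersion from a positively curved manifold whose fibers have larger dimension than its base. The Petersen--Wilhelm conjecture, that the fibers always have smaller dimension, was disproved in \cite{CGS} by examples in which the two dimensions are equal.
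\end{remark}

\begin{remark}\label{gap} Section 3 of \cite{Sc} considers homotopic stable spheres $f_1$ and $f_2=\gamma\circ f_1\circ\gamma_0$ in the universal cover, where $\gamma$ is the deck transformation and $\gamma_0$ is the antipodal map. Their projections have the same image, and it is inferred that they differ by an orientation preserving reparametrization. But if the projection of $f_1$ is injective, the only reparametrization is $\gamma_0$, which reverses orientation. That step makes no use of curvature, and it already fails for the product metric on $S^2\times S^3$. To see this take $\gamma(x,y)=(-x,\rho y)$ with $\rho$ a reflection, and $f_1(x)=(x,y)$ with $\rho y\neq y$. The antipodal symmetry of the normal bundle, on which both proofs in \cite{Sc} depend, is thus not established.
\end{remark}

\end{document}
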